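```latex
\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide,mathtools,amssymb,amsthm}
\allowdisplaybreaks

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\om}{\Omega}
\newcommand{\ga}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\Cic}{C^{\infty}_{c}}
\newcommand{\ip}{\mathbin{\lrcorner}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\bnorm}[1]{\big\|#1\big\|}
\newcommand{\scp}[2]{\langle#1,#2\rangle}
\newcommand{\bscp}[2]{\big\langle#1,#2\big\rangle}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\renewcommand{\subset}{\subseteq}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
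\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\begin{document}

\title[Dimension-Free Hodge Decompositions]
{Dimension-Free Hodge Decompositions on Convex Sets\\
and the Beurling--Ahlfors Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $L^{p}$ Hodge decomposition of differential forms holds on every
open convex subset of $\R^{n}$, for all $1<p<\infty$, with constants
that depend neither on the set, nor on the dimension, nor on the degree.
In particular, the Beurling--Ahlfors operator on forms over $\R^{n}$
has norm at most $58(p^{*}-1)$, where $p^{*}=\max\{p,p/(p-1)\}$.
This solves the problem of finding a dimension-free bound for this operator,
and it proves the conjecture of Iwaniec and Martin up to an absolute factor.
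The proof rests on a bilinear estimate for heat flows, in which pointwise bounds
for first order operators are replaced by an $L^{2}$ estimate with a scalar weight.
As an application, the conjectured exponents for the integrability
and for removable singularities of $K$-quasiregular mappings
are obtained in all dimensions, with $K$ replaced by $1000K$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:int}

Every square integrable differential form on an open set $\om\subset\R^{n}$ is the sum
of a closed form and a limit of compactly supported co-exact forms.
The two parts are orthogonal, so neither of them is larger than the form itself,
whatever the set and the dimension. In $L^{p}$ with $p\neq2$ the projectors
are singular integral operators. They need not be bounded, and when they are,
the size of their norms governs the exponents in several nonlinear problems.

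To be precise, let $n\geq2$ and let $\Lambda=\bigoplus_{k=0}^{n}\Lambda^{k}$ be the exterior
algebra of $\R^{n}$ with its Euclidean norm. The exterior derivative
$d=\sum_{j}e_{j}\wedge\p_{j}$ and its formal adjoint $\delta=-\sum_{j}e_{j}\ip\p_{j}$
give the de Rham complex and its dual,
\begin{align*}
\cdots\xrightarrow{\;d\;}L^{p}(\om;\Lambda^{k-1})\xrightarrow{\;d\;}
L^{p}(\om;\Lambda^{k})&\xrightarrow{\;d\;}L^{p}(\om;\Lambda^{k+1})\xrightarrow{\;d\;}\cdots,\\
\cdots\xleftarrow{\;\delta\;}L^{p}(\om;\Lambda^{k-1})\xleftarrow{\;\delta\;}
L^{p}(\om;\Lambda^{k})&\xleftarrow{\;\delta\;}L^{p}(\om;\Lambda^{k+1})\xleftarrow{\;\delta\;}\cdots,
\end{align*}
where the boundary condition is attached to $\delta$. For $1<p<\infty$ we put
$$\calN^{p}(\om):=\big\{\omega\in L^{p}(\om;\Lambda):d\omega=0\big\},\qquad
\calR^{p}(\om):=\overline{\delta\Cic(\om;\Lambda)}^{L^{p}},$$
and we write $q:=p/(p-1)$ and $p^{*}:=\max\{p,q\}$. Our main result is the following.

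\begin{theorem}
\label{thm:main}
Let $\om\subset\R^{n}$ be open and convex, and let $1<p<\infty$. Then
$$L^{p}(\om;\Lambda)=\calN^{p}(\om)\oplus\calR^{p}(\om),$$
and for all $\alpha\in\calN^{p}(\om)$ and $\beta\in\calR^{p}(\om)$
$$\norm{\alpha-\beta}_{p}\leq59(p^{*}-1)\norm{\alpha+\beta}_{p}.$$
In particular, both projectors have norm at most $30(p^{*}-1)$.
\end{theorem}

The set $\om$ may be unbounded, and the theorem is of interest already for $\om=\R^{n}$.
In this case the reflection $\alpha+\beta\mapsto\alpha-\beta$ is the
\emph{Beurling--Ahlfors operator}
$$S=(d\delta-\delta d)(d\delta+\delta d)^{-1}.$$
It was studied by Iwaniec and Martin \cite{IM1993,IM1996} because of its role
for quasiregular mappings. They showed that its norm in $L^{p}(\R^{n};\Lambda)$
is at least $p^{*}-1$, and they conjectured that this is the exact value for every $n\geq2$.
Their upper bound grows with $n$. So do the later bounds by Ba\~nuelos and Lindeman \cite{BL1997}
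and by Petermichl, Slavin, and Wick \cite{PSW2011}.
The best bound for large $n$ that we know of is Hyt\"onen's \cite{H2011},
\begin{equation}
\label{eq:hyt}
\norm{S}_{p\to p}\leq\Big(\frac{n}{2}+1\Big)(p^{*}-1).
\end{equation}
For the vector of Riesz transforms, bounds independent of $n$ go back to Stein \cite{St1983}.
The problem of finding such a bound for $S$, with any dependence on $p$,
is discussed in \cite{BL1997,H2011} and in the survey \cite{B2010}.
Theorem \ref{thm:main} solves it, and the dependence on $p$ has the conjectured order.
We do not obtain the conjectured constant itself.

A bound for $S$ leads to exponents in the theory of quasiregular mappings.
Recall that $f\in W^{1,n}_{\mathsf{loc}}(U;\R^{n})$, with $U\subset\R^{n}$ open,
is \emph{$K$-quasiregular} if
\begin{equation}
\label{eq:dist}
|Df|^{n}\leq K\det Df\qquad\text{almost everywhere},
\end{equation}
where $K\geq1$ and $|Df|$ is the operator norm.

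\begin{corollary}
\label{cor:main}
Let $n\geq2$, $K\geq1$, and $K':=1000K$.
\begin{itemize}
\item[\bf(i)]
If $f\in W^{1,r}_{\mathsf{loc}}(U;\R^{n})$ satisfies \eqref{eq:dist} and $r>\frac{nK'}{K'+1}$,
then $f\in W^{1,p}_{\mathsf{loc}}(U;\R^{n})$ for all $1\leq p<\frac{nK'}{K'-1}$.
\item[\bf(ii)]
If $X\subset U$ is relatively closed and has Hausdorff dimension less than $\frac{n}{K'+1}$,
then every bounded $K$-quasiregular mapping on $U\setminus X$
extends to a $K$-quasiregular mapping on $U$.
\end{itemize}
\end{corollary}

Higher integrability is due to Gehring \cite{G1973}. The results below the exponent $n$
and the removability of sets of positive dimension are due to Iwaniec and Martin \cite{IM1993}
for even $n$ and to Iwaniec \cite{I1992} for all $n$. In this theory, see \cite{IM2001},
the place of the factor $1000$ is taken by a constant depending on $n$.
The statements are conjectured to hold with $K'=K$, and in the plane this is
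a consequence of Astala's work \cite{A1994}.

Let us describe the approach. If $f_{t}$ and $g_{t}$ are the heat extensions
of two forms on $\R^{n}$, then
$$\scp{Sf}{g}_{L^{2}}=2\int_{0}^{\infty}
\big(\scp{\delta f_{t}}{\delta g_{t}}_{L^{2}}-\scp{df_{t}}{dg_{t}}_{L^{2}}\big)\,dt.$$
The use of such formulas together with Bellman functions goes back to
Petermichl and Volberg \cite{PV2002} and Nazarov and Volberg \cite{NV2004};
for forms see \cite{PSW2011}. It gives a dimension-free bound for the integral
of $|\nabla f_{t}||\nabla g_{t}|$. The dimension enters when $d$ and $\delta$ are compared
with $\nabla$, since for a $k$-form one only has
$$|d\omega|\leq\sqrt{k+1}\,|\nabla\omega|,\qquad
|\delta\omega|\leq\sqrt{n-k+1}\,|\nabla\omega|.$$
After integration there is no such loss, by Gaffney's identity
$\norm{d\omega}_{2}^{2}+\norm{\delta\omega}_{2}^{2}=\norm{\nabla\omega}_{2}^{2}$.
We apply this identity to $hf_{t}$ and to $h^{-1}g_{t}$, where $h$ is a scalar weight
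built from $|f_{t}|$ and $|g_{t}|$. The commutators with $h$ involve only
the symbols of $d$ and $\delta$, whose norms do not depend on $n$.
The Bellman function we use is that of Nazarov and Treil \cite{NT1997},
and the weight appears in the analysis of its Hessian by Dragi\v{c}evi\'c and Volberg \cite{DV2012}.
What we add is that the Hessian also controls the two commutators.
On a convex domain it controls the boundary term in Gaffney's identity as well.

We comment on earlier results for domains. On Lipschitz domains the decomposition fails
in general for large $p$, see \cite{FMM1998}. On bounded strong Lipschitz domains
it holds in all degrees for $2n/(n+1)\leq p\leq2n/(n-1)$, see \cite{MM2018}.
For bounded convex domains and all $p$, the degrees $1$ and $n-1$ correspond
to the scalar Neumann and Dirichlet problems, which were treated by Geng and Shen \cite{GS2010}
and by Fromm \cite{F1993}. On complete manifolds, Bakry \cite{Ba1987} estimated
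Riesz transforms of forms under lower bounds for the Weitzenb\"ock terms,
with constants depending on the degree. A Bellman function proof of his theorem
for functions is given in \cite{CD2013}.

The paper is organised as follows. Section \ref{sec:summary} collects the estimates.
In Section \ref{sec:principle} we state the bilinear estimate from which all of them follow.
It is applied to operators with constant coefficients in Section \ref{sec:dirac}
and to the de Rham complex on convex sets in Section \ref{sec:derham},
where Theorem \ref{thm:main} is proved. Section \ref{sec:jac} contains an inequality
for Jacobians and the proof of Corollary \ref{cor:main}.
The bilinear estimate itself is proved in Section \ref{sec:weight},
which uses nothing from Sections \ref{sec:dirac}--\ref{sec:jac}.
Section \ref{sec:con} concludes.

Throughout, $E,E',E_{1},\dots$ are finite-dimensional real Hilbert spaces.
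Their norms and inner products are written $|\cdot|$ and $\scp{\cdot}{\cdot}$,
and $|\nabla u|^{2}=\sum_{j}|\p_{j}u|^{2}$.

\section{A Summary of the Estimates}
\label{sec:summary}

Besides Theorem \ref{thm:main} and Corollary \ref{cor:main},
we shall prove for all $n\geq2$ and $1<p<\infty$ that
\begin{align*}
\norm{S\omega}_{p}&\leq58(p^{*}-1)\norm{\omega}_{p},
&&\text{Corollary \ref{cor:BA}},\\
\norm{\nabla\omega}_{p}&\leq58(p^{*}-1)\norm{(d\omega,\delta\omega)}_{p},
&&\text{Corollary \ref{cor:gaffney}},\\
\norm{(d\omega,\delta\omega)}_{p}&\leq58(p^{*}-1)\norm{\nabla\omega}_{p},
&&\text{Corollary \ref{cor:gaffney}},\\
\Big|\int_{\R^{n}}|Df|^{p-n}\det Df\Big|&\leq1000\,\Big|1-\frac{n}{p}\Big|\int_{\R^{n}}|Df|^{p},
&&\text{Theorem \ref{thm:jac}},
\end{align*}
where $\omega\in\Cic(\R^{n};\Lambda)$ and $f\in\Cic(\R^{n};\R^{n})$.

\begin{remark}
\label{rem:order}
By the lower bound $p^{*}-1$ of Iwaniec and Martin, the first estimate is optimal
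up to an absolute factor. For $K>1$ the mapping $x\mapsto|x|^{1/K-1}x$ is $K$-quasiregular,
and it belongs to $W^{1,p}_{\mathsf{loc}}$ exactly for $p<nK/(K-1)$.
Hence, for $K\geq2$, the largest gain of integrability over $n$ that is shared by all $K$-quasiregular
mappings lies between $n/(1000K)$ and $2n/K$.
\end{remark}

We have not optimised the numerical constants, and for $n\leq114$
the first estimate does not improve on \eqref{eq:hyt}.
The following question of Iwaniec and Martin is not answered here.

\begin{problem}
Can the factors $58$ in the first estimate and $1000$ in the last one
be replaced by $1$ for all $n$?
\end{problem}

\section{The Bilinear Principle}
\label{sec:principle}

In this section we isolate the properties of the de Rham complex that matter.
A homogeneous first order operator with constant coefficients and its symbol are
$$A=\sum_{j=1}^{n}a_{j}\p_{j},\qquad A(\xi)=\sum_{j=1}^{n}\xi_{j}a_{j},$$
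with linear maps $a_{j}:E\to E'$. We write $A^{\top}:=\sum_{j}a_{j}^{\top}\p_{j}$.

\begin{definition}
The operator $A$ is \emph{normalised} if $|A(\xi)w|\leq|\xi||w|$
for all $\xi\in\R^{n}$ and $w\in E$. It is of \emph{Dirac type} if equality always holds.
\end{definition}

If $A$ is normalised, then so is $A^{\top}$. The gradient is of Dirac type.
So is $\omega\mapsto(d\omega,\delta\omega)$, because
$|\xi\wedge w|^{2}+|\xi\ip w|^{2}=|\xi|^{2}|w|^{2}$ for $w\in\Lambda$.

For the rest of this section, $\om$ is either $\R^{n}$ or a bounded domain
with smooth boundary $\ga$. If $\om=\R^{n}$, all conditions and integrals on $\ga$ are omitted.

\begin{definition}
\label{def:adm}
Let $E_{x}\subset E$, $x\in\ga$, be linear subspaces, and let $W$ be a continuous field
of symmetric non-negative maps $E\to E$ on $\ga$. Consider the closed form
$$\fa(u,v):=\int_{\om}\scp{\nabla u}{\nabla v}+\int_{\ga}\scp{Wu}{v}$$
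with domain
$$V:=\big\{u\in H^{1}(\om;E):u(x)\in E_{x}\text{ for almost all }x\in\ga\big\},$$
and let $L$ be the associated self-adjoint operator in $L^{2}(\om;E)$.
For a normalised operator $A$ we call the pair $(\fa,A)$ \emph{admissible} if
\begin{itemize}
\item[\bf(A1)]
$\norm{Au}_{2}^{2}\leq\fa(u,u)$ for all $u\in V$,
\item[\bf(A2)]
$\dom L^{m}$ embeds continuously into $W^{1,\infty}(\om;E)$ for some $m\in\N$.
\end{itemize}
\end{definition}

Condition (A2) only serves to justify computations. Neither $m$ nor the norm
of the embedding enters the result.

\begin{theorem}
\label{thm:bil}
Let $(\fa_{1},A_{1})$ and $(\fa_{2},A_{2})$ be admissible pairs on $\om$
for functions with values in $E_{1}$ and $E_{2}$, and let $1<p<\infty$.
Then for all $f\in\Cic(\om;E_{1})$ and $g\in\Cic(\om;E_{2})$
$$\int_{0}^{\infty}\!\!\int_{\om}\big|A_{1}e^{-tL_{1}}f\big|\,\big|A_{2}e^{-tL_{2}}g\big|\,dx\,dt
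\leq29(p^{*}-1)\norm{f}_{p}\norm{g}_{q}.$$
\end{theorem}

The proof is given in Section \ref{sec:weight}.

\section{Dirac-Type Operators and Gaffney Type Inequalities}
\label{sec:dirac}

We begin with $\om=\R^{n}$. Here $V=H^{1}$, $L=-\Delta$, and $\dom L^{m}=H^{2m}$.
By Plancherel's theorem and Sobolev's embedding,
every normalised operator forms an admissible pair with the Dirichlet integral.

\begin{theorem}
\label{thm:mult}
Let $A$ and $B$ be normalised, with symbols $A(\xi):E\to E'$ and $B(\xi):E'\to E''$.
Then the Fourier multiplier $T$ with symbol $|\xi|^{-2}B(\xi)A(\xi)$ satisfies
$$\norm{Tf}_{p}\leq58(p^{*}-1)\norm{f}_{p},\qquad f\in L^{p}(\R^{n};E),\quad1<p<\infty.$$
\end{theorem}

\begin{proof}
Let $f\in\Cic(\R^{n};E)$ and $g\in\Cic(\R^{n};E'')$.
As $|\xi|^{-2}=2\int_{0}^{\infty}e^{-2t|\xi|^{2}}dt$, Plancherel's theorem gives
$$\scp{Tf}{g}_{L^{2}}
=2\int_{0}^{\infty}\bscp{Ae^{t\Delta}f}{B^{\top}e^{t\Delta}g}_{L^{2}}\,dt.$$
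The claim follows from Theorem \ref{thm:bil} by duality and density.
\end{proof}

\begin{corollary}
\label{cor:BA}
The Beurling--Ahlfors operator satisfies $\norm{S}_{p\to p}\leq58(p^{*}-1)$,
both for real and for complex forms on $\R^{n}$.
\end{corollary}

\begin{proof}
Put $A(\xi)w:=(\xi\wedge w,-\xi\ip w)$ and $B(\xi)(w_{1},w_{2}):=-\xi\ip w_{1}-\xi\wedge w_{2}$.
Then $A$ and $B^{\top}$ are of Dirac type, and
$$|\xi|^{-2}B(\xi)A(\xi)w=|\xi|^{-2}\big(\xi\wedge(\xi\ip w)-\xi\ip(\xi\wedge w)\big)$$
is the symbol of $S$. For complex forms we let $A$ and $B$ act on the real and imaginary parts,
that is, we take $E=\Lambda\times\Lambda$.
\end{proof}

\begin{corollary}
\label{cor:gaffney}
Let $A$ be of Dirac type and let $B$ be normalised, both acting on $E$-valued functions.
Then for $1<p<\infty$ and all $u\in W^{1,p}(\R^{n};E)$
$$\norm{Bu}_{p}\leq58(p^{*}-1)\norm{Au}_{p}.$$
This applies in particular to $\nabla$ and $(d,\delta)$, in either order.
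\end{corollary}

\begin{proof}
We have $A(\xi)^{\top}A(\xi)=|\xi|^{2}$. Hence $Bu=TAu$ for $u\in\Cic(\R^{n};E)$,
where $T$ has the symbol $|\xi|^{-2}B(\xi)A(\xi)^{\top}$.
Now use Theorem \ref{thm:mult} and density.
\end{proof}

\section{The De Rham Complex on Convex Sets and Its Projectors}
\label{sec:derham}

For an open set $\om$ we regard $d$ as the maximal operator in $L^{2}(\om;\Lambda)$.
Its adjoint $d^{*}$ is the closure of $\delta$ on $\Cic(\om;\Lambda)$. Thus
$$L^{2}(\om;\Lambda)=\ker d\oplus\overline{\ran d^{*}}=\calN^{2}(\om)\oplus\calR^{2}(\om)$$
orthogonally. We denote the orthogonal projector onto $\calR^{2}(\om)$ by $Q_{\om}$
and put $S_{\om}:=1-2Q_{\om}$. Note that $S_{\R^{n}}=S$.

\subsection{Smooth Convex Domains}

We need the following classical facts on the Hodge Laplacian with absolute
boundary conditions, see \cite[Chapter 2]{Sch1995}, \cite[Section 5.9]{T2011},
and \cite[Chapter 5]{CDK2012}.

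\begin{proposition}
\label{prop:gaffney}
Let $\om$ be a bounded domain with smooth boundary $\ga$ and outer unit normal $\nu$,
and let $L:=d^{*}d+dd^{*}$.
\begin{itemize}
\item[\bf(i)]
$V:=\dom d\cap\dom d^{*}=\big\{u\in H^{1}(\om;\Lambda):\nu\ip u=0\text{ on }\ga\big\}$.
\item[\bf(ii)]
For all $u,v\in V$
$$\fa(u,v):=\scp{du}{dv}_{L^{2}}+\scp{\delta u}{\delta v}_{L^{2}}
=\int_{\om}\scp{\nabla u}{\nabla v}+\int_{\ga}\scp{Wu}{v}.$$
Here $Ww=\sum_{i=1}^{n-1}\kappa_{i}\,t_{i}\wedge(t_{i}\ip w)$, where the $t_{i}$ are orthonormal
principal directions and the $\kappa_{i}$ are the principal curvatures, positive for a ball.
\item[\bf(iii)]
For all $m\in\N$, $\dom L^{m}$ embeds continuously into $H^{2m}(\om;\Lambda)$.
\end{itemize}
\end{proposition}

If $\om$ is also convex, then $\scp{Ww}{w}=\sum_{i}\kappa_{i}|t_{i}\ip w|^{2}\geq0$.
Hence $\fa$ and $A=(d,\delta)$ form an admissible pair.

\begin{lemma}
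\label{lem:smooth}
Let $\om$ be bounded, smooth, and convex, let $1<p<\infty$, and let $f\in\Cic(\om;\Lambda)$. Then
$$\norm{S_{\om}f}_{p}\leq59(p^{*}-1)\norm{f}_{p},\qquad Q_{\om}f\in\calR^{p}(\om).$$
\end{lemma}

\begin{proof}
We drop the index $\om$. By Proposition \ref{prop:gaffney} (ii), a form in $\ker L$ is constant.
As $\nu$ attains every unit vector, the boundary condition forces this constant to have degree $0$.
So the orthogonal projector $\Pi$ onto $\ker L$ takes the mean value of the component of degree $0$.
It is a contraction in $L^{p}$, and $S\Pi=\Pi$.

Let $u\in V$. Then $Qu\in\overline{\ran d^{*}}\subset\ker d^{*}$ and $u-Qu\in\ker d$. Therefore
$$Su\in V,\qquad dSu=-du,\qquad\delta Su=\delta u.$$
Let $g\in\Cic(\om;\Lambda)$ and put $f_{t}:=e^{-tL}f$, $g_{t}:=e^{-tL}g$.
Since $S$ is self-adjoint,
$$-\frac{d}{dt}\scp{Sf_{t}}{g_{t}}_{L^{2}}
=\fa(f_{t},Sg_{t})+\fa(Sf_{t},g_{t})
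=2\scp{\delta f_{t}}{\delta g_{t}}_{L^{2}}-2\scp{df_{t}}{dg_{t}}_{L^{2}}.$$
The modulus of the right-hand side is at most $2\int_{\om}|Af_{t}||Ag_{t}|$.
For $t\to\infty$ we have $f_{t}\to\Pi f$ and $g_{t}\to\Pi g$ in $L^{2}$.
Thus Theorem \ref{thm:bil} yields
$$\big|\scp{Sf}{g}_{L^{2}}\big|
\leq\big|\scp{\Pi f}{g}_{L^{2}}\big|+58(p^{*}-1)\norm{f}_{p}\norm{g}_{q}
\leq59(p^{*}-1)\norm{f}_{p}\norm{g}_{q},$$
which is the first claim.

As $L$ has compact resolvent, there is $u\in\dom L$ with $Lu=f-\Pi f$.
It lies in $\dom L^{m}$ for every $m$, so it is smooth up to $\ga$.
Put $\eta:=du$. Then $\eta\in\ker d\c, $ more precisely $\eta\in\ker d\cap\dom d^{*}\subset V$,
and $f=\delta\eta+(d\delta u+\Pi f)$ shows $Qf=\delta\eta$.
Let $\varrho$ be the distance to $\ga$. Choose a smooth function $\chi$ with $\chi=0$ on $[0,1]$
and $\chi=1$ on $[2,\infty)$. For small $\eps>0$ we have $\chi(\varrho/\eps)\eta\in\Cic(\om;\Lambda)$ and
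$$\delta\big(\chi(\varrho/\eps)\eta\big)
=\chi(\varrho/\eps)\delta\eta-\eps^{-1}\chi'(\varrho/\eps)\nabla\varrho\ip\eta.$$
The boundary condition gives $\nabla\varrho\ip\eta=O(\varrho)$ near $\ga$.
So the last term is uniformly bounded and is supported in a set of measure $O(\eps)$.
Hence the left-hand side tends to $\delta\eta$ in $L^{p}$.
\end{proof}

\subsection{Arbitrary Convex Sets}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Every compact subset of $\om$ lies in the interior of a compact polytope
$\{\ell_{1}\leq0,\dots,\ell_{N}\leq0\}\subset\om$ with non-constant affine functions $\ell_{i}$.
For large $M$ it then also lies in $\{\sum_{i}e^{M\ell_{i}}<1\}$,
which is a smooth convex domain inside the polytope.
Hence $\om$ is the union of an increasing sequence of bounded smooth convex domains $\om_{j}$.

We extend forms on $\om_{j}$ by zero. The spaces $\calR^{2}(\om_{j})$ increase,
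and their union is dense in $\calR^{2}(\om)$. Therefore the orthogonal projectors $Q_{j}$
of $L^{2}(\om;\Lambda)$ onto these spaces converge strongly to $Q_{\om}$.
Let $f\in\Cic(\om;\Lambda)$. For large $j$ we have $\supp f\subset\om_{j}$,
and Lemma \ref{lem:smooth} gives
$$\norm{f-2Q_{j}f}_{p}\leq59(p^{*}-1)\norm{f}_{p},\qquad Q_{j}f\in\calR^{p}(\om).$$
So $Q_{j}f\to Q_{\om}f$ weakly in $L^{p}$, and we obtain for every $1<p<\infty$
\begin{equation}
\label{eq:limit}
\norm{S_{\om}f}_{p}\leq59(p^{*}-1)\norm{f}_{p},\qquad
Q_{\om}f\in\calR^{p}(\om),\qquad
f-Q_{\om}f\in\calN^{p}(\om).
\end{equation}
By density $Q_{\om}$ extends to $L^{p}(\om;\Lambda)$. As both subspaces are closed,
\eqref{eq:limit} holds for all $f\in L^{p}(\om;\Lambda)$.

It remains to see that the sum is direct. By definition, $\calN^{p}$ annihilates $\calR^{q}$
and $\calR^{p}$ annihilates $\calN^{q}$. A form in $\calN^{p}\cap\calR^{p}$ thus annihilates
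$\calN^{q}+\calR^{q}=L^{q}$, and so it vanishes.
Finally, the projectors are $\frac12(1\pm S_{\om})$, and $1+59(p^{*}-1)\leq60(p^{*}-1)$.
\end{proof}

\begin{remark}
Both subspaces are sums of their homogeneous parts, so the decomposition respects the degree.
The Hodge star operator turns Theorem \ref{thm:main} into the decomposition
$L^{p}=\ker\delta\oplus\overline{d\Cic}$ for the other boundary condition, with the same constants.
\end{remark}

\section{The Jacobian and Quasiregular Mappings}
\label{sec:jac}

In this section $|M|$ is the operator norm of a matrix $M$,
and $|M|^{p-n}\det M$ is understood to be $0$ for $M=0$.
The following inequality is conjectured to hold with $1$ in place of $1000$,
see \cite{IM2001,I2002}. The arguments of this section are those of Iwaniec, Martin,
and Sbordone \cite{I1992,IM1993,IS1994,IM2001}, including the use of the Schwarz lemma.
We carry them out to keep track of the constant. The new input is Corollary \ref{cor:BA},
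which we apply to forms of degree close to $n/2$.

\begin{theorem}
\label{thm:jac}
Let $n\geq2$ and $1<p<\infty$. Then for all $f\in W^{1,p}(\R^{n};\R^{n})$
$$\Big|\int_{\R^{n}}|Df|^{p-n}\det Df\Big|
\leq1000\,\Big|1-\frac{n}{p}\Big|\int_{\R^{n}}|Df|^{p}.$$
\end{theorem}

\begin{proof}
Put $\theta:=1-n/p$ and $w:=|Df|^{p}$. We may assume $\int w=1$.
Since $|\det M|\leq|M|^{n}$, we may also assume $|\theta|\leq1/1000$.
Let $l:=\lfloor n/2\rfloor$ and
$$\alpha:=df^{1}\wedge\dots\wedge df^{l},\qquad
\beta:=df^{l+1}\wedge\dots\wedge df^{n},\qquad
a:=\frac{l}{p},\qquad b:=\frac{n-l}{p}.$$
Then $1-a=b+\theta$. Moreover, $\frac12\leq\frac{n-l}{n}\leq\frac23$ implies $0.49\leq b\leq0.67$.
By Hadamard's inequality we can write
$$*\alpha=w^{a}\gamma_{0},\qquad\beta=w^{b}\beta_{0},\qquad|\gamma_{0}|,|\beta_{0}|\leq1,$$
and we have $\scp{\beta}{*\alpha}=\det Df$.

Let $Q:=\frac12(1-S)$. If $f$ is approximated in $W^{1,p}$ by test functions,
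then $\alpha$ and $\beta$ are approximated in $L^{1/a}$ and $L^{1/b}$ by elements of $d\Cic$.
As $*\,d\Cic=\delta\Cic$, we get
\begin{equation}
\label{eq:Qab}
Q\beta=0,\qquad Q(*\alpha)=*\alpha.
\end{equation}
We extend $\scp{\cdot}{\cdot}$ complex bilinearly and define
$$\Phi(z):=\int_{\R^{n}}\bscp{Q(w^{z}\beta_{0})}{w^{1-z}\gamma_{0}},\qquad0<\re z<1.$$
For $r:=1/\re z$ the forms $w^{z}\beta_{0}$ and $w^{1-z}\gamma_{0}$ lie in the unit balls
of $L^{r}$ and of its dual. So $|\Phi(z)|\leq30(r^{*}-1)$ by Corollary \ref{cor:BA}.
If $\beta_{0}$ and $\gamma_{0}$ are replaced by zero outside $\{1/j\leq w\leq j\}$,
a set of finite measure, then the resulting functions are holomorphic and obey the same bound.
They converge pointwise to $\Phi$ for $j\to\infty$. Hence $\Phi$ is holomorphic.

By \eqref{eq:Qab} and the symmetry of $Q$ we have $\Phi(b)=0$ and
$$\Phi(b+\theta)=\Phi(1-a)=\int_{\R^{n}}\scp{w^{1-a}\beta_{0}}{*\alpha}
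=\int_{\R^{n}}|Df|^{p-n}\det Df.$$
On the disc $|z-b|\leq\frac18$ we have $\frac15\leq\re z\leq\frac45$.
There $r^{*}\leq5$, and thus $|\Phi|\leq120$.
The Schwarz lemma gives $|\Phi(b+\theta)|\leq960|\theta|$.
\end{proof}

For $K\geq1$ and $K'=1000K$ we introduce the interval
$$I_{K}:=\Big(\frac{nK'}{K'+1},\frac{nK'}{K'-1}\Big)
=\Big\{p>1:1000\,\Big|1-\frac{n}{p}\Big|<\frac{1}{K}\Big\}.$$

\begin{lemma}
\label{lem:cacc}
Let $p\in I_{K}$ and let $f\in W^{1,p}_{\mathsf{loc}}(U;\R^{n})$ satisfy \eqref{eq:dist}.
Then for all Lipschitz functions $\varphi\geq0$ with compact support in $U$
$$\norm{\varphi Df}_{p}\leq C\,\bnorm{|f||\nabla\varphi|}_{p},$$
where $C=C(n,K,p)$ is locally bounded in $p\in I_{K}$.
\end{lemma}

\begin{proof}
The functions $M\mapsto|M|^{p}$ and $M\mapsto|M|^{p-n}\det M$ are positively homogeneous
of degree $p$ and Lipschitz on the unit sphere. So their values at $M$ and $M+N$
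differ by at most $c(|M|+|N|)^{p-1}|N|$, with $c=c(n,p)$ locally bounded in $p$.
We take $M:=\varphi Df$ and $N:=f\otimes\nabla\varphi$, so that $M+N=D(\varphi f)$.
By \eqref{eq:dist} and Theorem \ref{thm:jac} for $\varphi f$,
$$\frac{1}{K}\int|M|^{p}\leq\int|M|^{p-n}\det M
\leq1000\,\Big|1-\frac{n}{p}\Big|\int|M|^{p}+2c\int\big(|M|+|N|\big)^{p-1}|N|.$$
As $p\in I_{K}$, Young's inequality allows us to absorb all terms with $M$ on the left.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(i): Let $p_{0}$ be the supremum of all $p\in I_{K}$ with $f\in W^{1,p}_{\mathsf{loc}}$,
and suppose $p_{0}\in I_{K}$. By Sobolev's embedding $f\in L^{p_{0}}_{\mathsf{loc}}$.
Letting $p\uparrow p_{0}$ in Lemma \ref{lem:cacc} shows $f\in W^{1,p_{0}}_{\mathsf{loc}}$.
Now let $B$ be a ball with $\overline{2B}\subset U$. We apply Lemma \ref{lem:cacc}
to $f$ minus its mean value over $2B$ and use the Sobolev--Poincar\'e inequality.
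With $s:=\max\{1,np_{0}/(n+p_{0})\}<p_{0}$ this gives
$$\Big(\frac{1}{|B|}\int_{B}|Df|^{p_{0}}\Big)^{1/p_{0}}
\leq C\Big(\frac{1}{|2B|}\int_{2B}|Df|^{s}\Big)^{1/s}$$
with $C$ independent of $B$. By Gehring's lemma \cite{G1973}, in the form due to Giaquinta
and Modica \cite{GM1979}, such a reverse H\"older inequality implies
$Df\in L^{p_{0}+\eps}_{\mathsf{loc}}$ for some $\eps>0$. This contradicts the choice of $p_{0}$.

(ii): Choose $p\in I_{K}$ with $\dim X<n-p$, and let $0\leq\varphi\in\Cic(U)$.
For $j\in\N$ we cover $X\cap\supp\varphi$ by finitely many open balls whose radii satisfy
$\sum_{i}r_{i}^{n-p}<1/j$. Let $\eta_{j}$ be the maximum of standard cut-off functions
that equal $1$ on these balls and vanish outside their doubles.
Then $0\leq\eta_{j}\leq1$ and $\eta_{j}\to0$ in $W^{1,p}(\R^{n})$.
The functions $\varphi_{j}:=(1-\eta_{j})\varphi$ have compact support in $U\setminus X$.
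As $f$ is bounded, Lemma \ref{lem:cacc} shows that $\varphi_{j}f$ is bounded in $W^{1,p}$,
and $\varphi_{j}f\to\varphi f$ in $L^{p}$. Hence $f\in W^{1,p}_{\mathsf{loc}}(U;\R^{n})$.
Since $X$ is a null set, \eqref{eq:dist} holds in $U$,
and (i) gives $f\in W^{1,n}_{\mathsf{loc}}(U;\R^{n})$.
\end{proof}

\section{The Construction of the Weight}
\label{sec:weight}

We now prove Theorem \ref{thm:bil}. The operators $A_{1}$ and $A_{2}$
enter only through the following estimate of Caccioppoli type.

\begin{lemma}
\label{lem:weight}
Let $(\fa,A)$ be admissible, let $u\in V$, and let $h$ be a bounded real Lipschitz function. Then
$$\norm{hAu}_{2}
\leq\Big(\int_{\om}h^{2}|\nabla u|^{2}+\int_{\ga}h^{2}\scp{Wu}{u}\Big)^{1/2}
+2\,\bnorm{|\nabla h||u|}_{2}.$$
\end{lemma}

\begin{proof}
We have $hu\in V$ and $hAu=A(hu)-A(\nabla h)u$, where the last term is the symbol
evaluated at $\xi=\nabla h$. By (A1) and since $A$ is normalised,
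$$\norm{hAu}_{2}\leq\fa(hu,hu)^{1/2}+\bnorm{|\nabla h||u|}_{2}.$$
It remains to use $|\nabla(hu)|\leq|h||\nabla u|+|\nabla h||u|$ and the triangle inequality.
\end{proof}

\subsection{The Bellman Function}

Let $p>2$, so that $1<q<2$. We fix $\eps>0$ and put
$$\sigma:=\frac{q(q-1)}{6}\in\Big(0,\frac13\Big).$$
For $(u,v)\in E_{1}\times E_{2}$ let
$$F:=|u|,\qquad G:=\big(|v|^{2}+\eps^{2}\big)^{1/2},\qquad
\rho:=FG^{1-q},\qquad\tau:=\max\{F^{p-2},G^{2-q}\}.$$
Because $(q-1)(p-2)=2-q$, we have $\tau=\max\{F,G^{q-1}\}^{p-2}$.
Hence $\tau$ is locally Lipschitz with $\tau\geq\eps^{2-q}$.
It equals $G^{2-q}$ for $\rho\leq1$ and $F^{p-2}$ for $\rho\geq1$.
The function of Nazarov and Treil \cite{NT1997}, regularised at $v=0$, is
$$\calB(u,v):=F^{p}+G^{q}-\eps^{q}+\sigma
\begin{cases}
F^{2}G^{2-q},&\text{if }\rho\leq1,\\
\frac{2}{p}F^{p}+\big(1-\frac{2}{p}\big)G^{q},&\text{if }\rho\geq1.
\end{cases}$$
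We have $\calB(0,0)=0$, and by Young's inequality
\begin{equation}
\label{eq:size}
0\leq\calB\leq\Big(1+\frac{2\sigma}{p}\Big)F^{p}+\Big(1+\sigma-\frac{2\sigma}{p}\Big)G^{q}.
\end{equation}
The two expressions in the definition agree to first order at $\rho=1$.
So $\calB$ is of class $C^{1}$, with gradient $(\lambda_{1}u,\lambda_{2}v)$, where
\begin{equation}
\label{eq:lambda}
\lambda_{1}:=pF^{p-2}+2\sigma\tau,\qquad
\lambda_{2}:=qG^{q-2}+\sigma(2-q)G^{q-2}\min\{\rho^{2},1\}.
\end{equation}
This gradient is Lipschitz on bounded sets. As $G^{q-2}\geq\tau^{-1}$, we have
\begin{equation}
\label{eq:lower}
\lambda_{1}\geq\sigma\tau,\qquad\lambda_{2}\geq\sigma\tau^{-1}.
\end{equation}

\subsection{The Estimate at a Fixed Time}

In this subsection $u\in V_{1}$ and $v\in V_{2}$ are bounded Lipschitz functions,
and $F,G,\rho,\tau,\lambda_{1},\lambda_{2}$ are evaluated at $(u(x),v(x))$.
Then $\lambda_{1}u\in V_{1}$ and $\lambda_{2}v\in V_{2}$. Indeed, these functions
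are Lipschitz and belong to $H^{1}$ by the chain rule, and they are scalar multiples
of $u$ and $v$ at each boundary point. Our weight is
$$h:=\tau^{1/2}.$$
Both $h$ and $h^{-1}$ are bounded and Lipschitz.

\begin{lemma}
\label{lem:point}
There is a measurable function $c\geq0$ such that almost everywhere in $\om$
\begin{equation}
\label{eq:c}
h^{-1}|\nabla v|\leq c,\qquad2|\nabla h||u|\leq c,\qquad2|\nabla h^{-1}||v|\leq c,
\end{equation}
and
\begin{equation}
\label{eq:H}
H:=\bscp{\nabla u}{\nabla(\lambda_{1}u)}+\bscp{\nabla v}{\nabla(\lambda_{2}v)}
\geq\sigma\big(h^{2}|\nabla u|^{2}+c^{2}\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $a:=h|\nabla u|$ and $b:=h^{-1}|\nabla v|$. We use
$\scp{\p_{j}u}{u}=F\p_{j}F$ and $\scp{\p_{j}v}{v}=G\p_{j}G$,
as well as $|\nabla F|\leq|\nabla u|$ and $|\nabla G|\leq|\nabla v|$.
According to \eqref{eq:lambda} we write $H=H_{1}+H_{2}+\sigma H_{3}$, where
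\begin{align*}
H_{1}&:=\bscp{\nabla u}{\nabla(pF^{p-2}u)}
=pF^{p-2}\big(|\nabla u|^{2}+(p-2)|\nabla F|^{2}\big)\geq0,\\
H_{2}&:=\bscp{\nabla v}{\nabla(qG^{q-2}v)}
=qG^{q-2}\big(|\nabla v|^{2}-(2-q)|\nabla G|^{2}\big)\geq q(q-1)b^{2}=6\sigma b^{2},\\
H_{3}&:=\bscp{\nabla u}{\nabla(2\tau u)}
+\bscp{\nabla v}{\nabla\big((2-q)G^{q-2}\min\{\rho^{2},1\}v\big)}.
\end{align*}
The gradients of two Lipschitz functions agree almost everywhere on the set
where the functions agree. So we may treat the sets $\{\rho<1\}$ and $\{\rho\geq1\}$ separately.

On $\{\rho<1\}$ we have $h=G^{1-q/2}$, and we put $c:=b$. Since $0<2-q<1$,
\begin{align*}
2|\nabla h||u|&=(2-q)\rho\,G^{q/2-1}|\nabla G|\leq b,\\
2|\nabla h^{-1}||v|&\leq(2-q)G^{q/2-1}|\nabla G|\leq b,
\end{align*}
which proves \eqref{eq:c}. Next, $G^{q-2}\rho^{2}=F^{2}G^{-q}$, and we compute
\begin{align*}
H_{3}&=2G^{2-q}|\nabla u|^{2}+4(2-q)FG^{1-q}\,\nabla F\cdot\nabla G
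+(2-q)F^{2}G^{-q}\big(|\nabla v|^{2}-q|\nabla G|^{2}\big)\\
&\geq2a^{2}-4(2-q)\rho\,ab-(2-q)(q-1)\rho^{2}b^{2}\\
&\geq2a^{2}-4ab-b^{2}.
\end{align*}
Consequently,
$$H\geq\sigma(2a^{2}-4ab+5b^{2})=\sigma\big(a^{2}+b^{2}+(a-2b)^{2}\big)\geq\sigma(a^{2}+c^{2}).$$

On $\{\rho\geq1\}$ we have $h=F^{p/2-1}$, and we put
$$s:=(p-2)F^{p/2-1}|\nabla F|,\qquad c:=(b^{2}+s^{2})^{1/2}.$$
Then $2|\nabla h||u|=s$. As $|v|\leq G\leq F^{p-1}$ on this set, also
$$2|\nabla h^{-1}||v|=(p-2)F^{-p/2}|\nabla F||v|\leq s.$$
This proves \eqref{eq:c}. Finally, $H_{3}=\frac{2}{p}H_{1}+\frac{2-q}{q}H_{2}\geq0$ and
$H_{1}\geq pa^{2}+s^{2}$. Therefore
$$H\geq pa^{2}+s^{2}+6\sigma b^{2}\geq\sigma(a^{2}+c^{2}),$$
as claimed.
\end{proof}

\begin{proposition}
\label{prop:static}
Let $\calD(u,v):=\fa_{1}(u,\lambda_{1}u)+\fa_{2}(v,\lambda_{2}v)$. Then
$$\int_{\om}|A_{1}u||A_{2}v|\leq\frac{1+\sqrt{2}}{\sigma}\,\calD(u,v).$$
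\end{proposition}

\begin{proof}
With $c$ from Lemma \ref{lem:point} we define $Y,Z\geq0$ by
$$Y^{2}:=\int_{\om}h^{2}|\nabla u|^{2}+\int_{\ga}h^{2}\scp{W_{1}u}{u},\qquad
Z^{2}:=\int_{\om}c^{2}+\int_{\ga}h^{-2}\scp{W_{2}v}{v}.$$
By \eqref{eq:H}, \eqref{eq:lower}, and $W_{1},W_{2}\geq0$,
$$\calD(u,v)=\int_{\om}H+\int_{\ga}\big(\lambda_{1}\scp{W_{1}u}{u}+\lambda_{2}\scp{W_{2}v}{v}\big)
\geq\sigma(Y^{2}+Z^{2}).$$
Lemma \ref{lem:weight} for the weights $h$ and $h^{-1}$, together with \eqref{eq:c}, gives
$$\norm{hA_{1}u}_{2}\leq Y+Z,\qquad\norm{h^{-1}A_{2}v}_{2}\leq2Z.$$
Now $2YZ\leq(\sqrt{2}+1)Y^{2}+(\sqrt{2}-1)Z^{2}$. By the Cauchy--Schwarz inequality we conclude
$$\int_{\om}|A_{1}u||A_{2}v|\leq2Z(Y+Z)\leq(1+\sqrt{2})(Y^{2}+Z^{2}),$$
and the assertion follows.
\end{proof}

\subsection{The Integration in Time}

\begin{proof}[Proof of Theorem \ref{thm:bil}]
Put $f_{t}:=e^{-tL_{1}}f$ and $g_{t}:=e^{-tL_{2}}g$. By (A1),
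$$\int_{0}^{\infty}\norm{A_{1}f_{t}}_{2}^{2}\,dt
\leq\int_{0}^{\infty}\fa_{1}(f_{t},f_{t})\,dt\leq\frac12\norm{f}_{2}^{2},$$
and likewise for $g$. This settles the case $p=2$. By symmetry and homogeneity
we may now assume $p>2$ and $\norm{f}_{p}=\norm{g}_{q}=1$.

On test functions $L_{1}$ and $L_{2}$ act as $-\Delta$, so $f$ and $g$ lie in the domains
of all their powers. Hence $t\mapsto(f_{t},g_{t})$ is continuously differentiable
from $[0,\infty)$ to $L^{2}$, and it is bounded in $W^{1,\infty}$ by (A2).
The function $\calB$ and its gradient vanish at the origin,
and the gradient is Lipschitz on bounded sets. By Taylor's formula,
$$\Psi(t):=\int_{\om}\calB(f_{t},g_{t})\geq0$$
is therefore finite and continuously differentiable, with
$$-\Psi'(t)=\scp{L_{1}f_{t}}{\lambda_{1}f_{t}}_{L^{2}}+\scp{L_{2}g_{t}}{\lambda_{2}g_{t}}_{L^{2}}
=\calD(f_{t},g_{t}).$$
Proposition \ref{prop:static} shows
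$$\int_{0}^{\infty}\!\!\int_{\om}|A_{1}f_{t}||A_{2}g_{t}|\,dx\,dt
\leq\frac{1+\sqrt{2}}{\sigma}\,\Psi(0).$$
The left-hand side does not depend on $\eps$. The integrand of $\Psi(0)$ vanishes outside
the compact set $\supp f\cup\supp g$. So \eqref{eq:size} yields
$\limsup_{\eps\to0}\Psi(0)\leq2+\sigma$. Finally, $q(q-1)=p/(p-1)^{2}$, and hence
$$\frac{2+\sigma}{\sigma}=\frac{12(p-1)^{2}}{p}+1
=12(p-1)-\frac{12(p-1)}{p}+1\leq12(p-1).$$
Since $12(1+\sqrt{2})<29$, the proof is complete.
\end{proof}

\section{Conclusion}
\label{sec:con}

The $L^{p}$ norms of the Hodge projectors on convex sets are at most an absolute multiple
of $p^{*}-1$. The proof uses two properties of the operator $(d,\delta)$:
the norm of its symbol, and Gaffney's identity with a non-negative boundary term.
It never compares $d\omega$ or $\delta\omega$ with $\nabla\omega$ at a single point,
which is why the degree and the dimension do not appear.
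For the same reason the bound on $\R^{n}$ holds for every second order multiplier
whose symbol is a product of two normalised first order symbols divided by $|\xi|^{2}$.

The triangle inequalities in Lemma \ref{lem:weight} lose a constant factor.
A proof of the exact conjectures of Iwaniec and Martin would need
a more precise treatment of the commutator terms.

\end{document}
```

Correction: in the proof of Lemma 5.2, the sentence after "Put $\eta:=du$" contains a stray fragment. It should begin "Then $\eta\in\ker d\cap\operatorname{dom} d^{*}\subseteq V$,".
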